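\documentclass[12pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\renewenvironment{proof}{\emph{Proof.}}{\hfill $\Box$ \medskip}
\newtheorem{observation}{Observation}

\title{The Euclidean Minimum Spanning Tree Can Change $n^{3-\varepsilon}$ Times under Pseudo-Algebraic Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Euclidean minimum spanning tree} (EMST) of $n$ moving points changes at most a near-cubic number of times. This holds for all \emph{pseudo-algebraic} motions, the standard model for kinetic data structures (KDS's), in which each algebraic test on a constant number of points changes its outcome a bounded number of times. The published lower bounds are essentially quadratic.

\vspace{5pt}
We show that the exponent $3$ is optimal in this model. For every $\varepsilon>0$ we construct a pseudo-algebraic motion of $n$ points in the plane whose EMST changes $\Omega(n^{3-\varepsilon})$ times. Along this motion, \emph{every} real polynomial of degree $D$ in the coordinates of $r$ points changes sign a number of times bounded in terms of $r$, $D$ and $\varepsilon$ alone. Hence, for no fixed $c>0$ can a KDS maintain the EMST with $O(n^{3-c})$ events under all pseudo-algebraic motions. This separates the model from polynomial trajectories, where such bounds on the number of changes do hold. The result extends to every $L_p$ metric.

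\vspace{5pt}
The main step is a series-parallel graph with $m$ edges, whose weight functions cross pairwise a constant number of times, and whose minimum spanning tree changes $m^{2-\varepsilon}$ times. This nearly matches the trivial quadratic upper bound.
\end{abstract}

\section{Introduction}
A \emph{kinetic data structure} (KDS), in the sense of Basch, Guibas and Hershberger~\cite{BGH}, keeps an attribute of a set of moving points up to date. It must do some work whenever the attribute changes. The worst-case number of changes is therefore the standard against which a KDS is measured.

Let $P$ be a set of $n$ points moving continuously in the plane. A \emph{Euclidean minimum spanning tree} (EMST) of $P$ is a tree on $P$ of least total length. The \emph{Yao graph} joins each point to its nearest neighbor in each of six wedges of angle $\pi/3$ around it, and it contains the EMST~\cite{Yao}.

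For the closest pair, the nearest neighbors and the Yao graph, the worst-case number of changes is nearly quadratic. The EMST is much less well understood. Rahmati, Abam, King, Whitesides and Zarei~\cite{RAKWZ} maintain it with a near-cubic number of events. They ask for a tight bound on its number of changes, and for a KDS with a sub-cubic number of events.

Their results are stated for polynomial trajectories. Like most analyses in this area, however, their event counts use only the fact that certain tests have a bounded number of roots. Motions with that property are called \emph{pseudo-algebraic}. In this paper we show that, over this class of motions, the cubic exponent cannot be lowered.

\subsection{Our Approach}
A series-parallel graph is a Boolean formula in which each variable occurs once. The formula is true on a set of edges when that set connects the two terminals. We look for a long sequence of edge sets that connect the terminals, such that the intersection of two consecutive sets does not. If each set in turn consists of the lightest edges, the minimum spanning tree must change at every step. The difficulty is to let each pair of edges exchange order only $O(1)$ times.

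We label the edges by lines in an auxiliary plane, with slopes from a Cantor set, and we visit a hierarchy of nested windows in that plane. Each level of the formula selects, from a family of parallel lines, the one passing through the current window. The selection uses a second family of lines, which is compared with a reflected copy of the current position. Only this reflection can make two edges exchange order repeatedly. The gaps in the Cantor set confine its effect on any one pair to at most $20$ windows.

We then draw the graph in a thin strip, using stationary points and leaving a gap for each edge. A row of moving points passes along the strip and stops $m$ times, where $m$ is the number of edges. At each stop it plays the entire sequence of edge weights, with a different moving point in each gap.

Repeating the same motion at every stop would not be pseudo-algebraic. We avoid this by encoding the weights in displacements that shrink very rapidly. Any polynomial test is then dominated by a single monomial, except during a bounded number of moves.

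\subsection{KDS Framework and Motion Model}\label{sec:model}
A KDS stores \emph{certificates}, each an algebraic condition on a constant number of points, which together prove that the stored attribute is correct. An \emph{event} is the failure of a certificate. Every change of the attribute requires an event. The usual assumption is that each certificate switches between true and false a bounded number of times~\cite{BGH,GR}.

Since we prove a lower bound, we adopt a strong form of this assumption that does not refer to a particular KDS. For integers $r,D\ge1$, a \emph{test of type $(r,D)$} is a polynomial of degree at most $D$, with arbitrary real coefficients, in the coordinates of at most $r$ of the points.

\begin{definition}
A motion has \emph{order $s$ for type $(r,D)$} if, for every test of that type, the set of times at which the test vanishes has at most $s$ connected components.
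\end{definition}

Polynomial trajectories of degree $d\geq 1$ have order $dD$. Comparing two distances is a test of type $(4,2)$. Orientation tests, in-circle tests, and comparisons with fixed grids or radii are covered as well. A motion is in \emph{general position} if the points never collide and any two different pairs of points are equidistant at only finitely many times.

\subsection{Other Related Work}
\paragraph{Kinetic EMST.}
Katoh, Tokuyama and Iwano~\cite{KTI} proved a near-cubic bound on the number of changes for linear motion. Rahmati and Zarei~\cite{RZ} proved one for algebraic motion, and~\cite{RAKWZ} gives a KDS with a near-cubic number of events.

For linear motion, Chan~\cite{Chan03} lowered the exponent to $25/9$. It became $8/3$ with the work of Marcus and Tardos~\cite{MT}, and recently $71/27$ with that of Chan and Zheng~\cite{CZ}. Combining Chan's reduction with a theorem of Sharir and Zahl~\cite{SZ} gives the exponent $8/3$ for polynomial trajectories of any fixed degree. These improvements all cut the distance functions into pseudo-segments. That approach fails for general curves, which may need quadratically many cuts (see~\cite{SZ}).

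Two groups of points passing through each other on a line cause $\Omega(n^2)$ changes. We know of no published lower bound of the form $n^{2+c}$, with $c>0$, in either motion model.

\paragraph{Kinetic MST in Graphs.}
For a graph with $n$ vertices, $m$ edges and linear weights, the minimum spanning tree (MST) changes $O(mn^{1/3})$ times, by Dey~\cite{Dey}. Eppstein~\cite{Epp} proved a lower bound of $\Omega(m\log n)$. Agarwal, Eppstein, Guibas and Henzinger~\cite{AEGH} gave algorithms for maintaining the tree. If any two weights are equal at most $s$ times, there are trivially at most $s\binom m2$ changes.

For the related problem of levels in an arrangement of $m$ such curves, Chan~\cite{Chan05} proved the bound $O(m^{2-1/(2s)})$. Levels correspond to uniform matroids, which are in general not graphic, and bounds for one problem do not directly transfer to the other.

\paragraph{Earlier Ideas Used Here.}
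Recursively replacing edges by small two-terminal networks is the method of Eppstein~\cite{Epp}. Staircases formed by nearly parallel lines at many scales appear in constructions of long monotone paths~\cite{Mat,BRSSS}. Bukh and Matou\v{s}ek~\cite{BM} use rapidly growing sequences to control the signs of polynomials. Moving a row of points past a fixed configuration is a common device in quadratic kinetic lower bounds.

\subsection{Main Contributions and Results}
For an odd integer $q\ge3$, put
\[
\varepsilon_q=\frac{\log 81}{\log(18q)} .
\]
Thus $\varepsilon_q\to0$ as $q\to\infty$. Constants in our $\Omega$-bounds may depend on $q$.

\paragraph{Kinetic EMST.}
We construct a motion of $n$ points in the plane whose EMST changes $\Omega(n^{3-\varepsilon_q})$ times (Theorem~\ref{thm:main}). This one motion has order $O(q(D+1)^{6r})$ for all types $(r,D)$ simultaneously. Apart from an arbitrarily small perturbation, all but $O(n/\log n)$ of the points are stationary, and the others move from left to right along one line. The Yao graph changes only a near-quadratic number of times, so the EMST changes almost a linear factor more often than this supergraph.

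\paragraph{Kinetic MST in Graphs.}
We construct series-parallel graphs with $m$ edges, any two of whose weights are equal at most $80q+61$ times, such that the MST changes at least $m^{2-\varepsilon_q}$ times (Theorem~\ref{thm:graph}). The same bound holds for the bottleneck edge between two fixed vertices. Thus an expression in $\min$ and $\max$ that uses each of $m$ such functions once can have near-quadratic complexity, although their minimum has near-linear complexity.

\paragraph{Scope.}
Our trajectories are piecewise linear with many pieces. We do not determine the number of changes for polynomial trajectories of bounded degree. Also, the order of our motion grows as $\varepsilon$ decreases. Table~\ref{tab} compares our bounds with the earlier ones.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
problem & previous lower bound & this paper & upper bound\\ \hline\hline
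EMST, order $s$ for type $(4,2)$ & $n^{2+o(1)}$ & $\Omega(n^{3-O(1/\log s)})$ & $O(n^3\beta_{s+2}(n))$\\ \hline
MST, $s$ crossings per pair & $m^{1+o(1)}$ & $\Omega(m^{2-O(1/\log s)})$ & $O(m^2)$\\ \hline
\end{tabular}
\vspace{8pt}
\caption{The worst-case number of changes, for a large constant $s$.}
\label{tab}
\end{table}

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:graph} constructs the series-parallel graph and its weights. Section~\ref{sec:emst} realizes the graph by moving points and proves that the motion is pseudo-algebraic. Section~\ref{sec:disc} lists open problems.

\section{Preliminaries}\label{sec:prelim}
Let $\lambda_s(n)=n\beta_s(n)$ be the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols. For fixed $s$ we have $\beta_s(n)=n^{o(1)}$. The following theorem is needed only for the upper bound.

\begin{theorem}[\cite{SA}]\label{thm:ds}
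Consider $n$ continuous functions, each defined on an interval, any two of which agree at most $s$ times. Their lower envelope has at most $\lambda_{s+2}(n)$ pieces.
\end{theorem}

The lower bounds use one standard consequence of the cut property.

\begin{observation}\label{obs:minimax}
If two vertices are joined by a path whose edges have weight at most $d$, then so are they in every minimum spanning tree.
\end{observation}

A \emph{read-once formula} is built from distinct variables by $\wedge$ and $\vee$. For a set $S$ of variables, let $F(S)$ be the value of $F$ when exactly the variables in $S$ are true. Reading variables as edges, $\wedge$ as series composition and $\vee$ as parallel composition gives a series-parallel graph $G(F)$ with a \emph{source} and a \emph{sink}. We have $F(S)=1$ if and only if the edges in $S$ connect the source to the sink.

Let $S_1,\dots,S_T$ be subsets of a finite set, and let $e,f$ be two of its elements. An index $h$ \emph{favors} $e$ if $e\in S_h$ and $f\notin S_h$, and it favors $f$ in the opposite case. List the favored elements in order of $h$, skipping the indices that favor neither. An \emph{alternation} of the pair $e,f$ is a change in this list.

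\begin{lemma}\label{lem:orders}
Suppose every pair has at most $s$ alternations. Then there are linear orders $\pi_1,\dots,\pi_T$ such that $S_h$ is an initial segment of $\pi_h$, and every pair changes its relative order at most $s$ times.
\end{lemma}
\begin{proof}
In $\pi_1$, sort the elements lexicographically by their membership in $S_1,\dots,S_T$, members first, breaking ties arbitrarily. Obtain $\pi_h$ from $\pi_{h-1}$ by moving $S_h$ to the front, preserving the order within $S_h$ and within its complement. For any pair, the element favored first, if there is one, is ahead in $\pi_1$. The order of the pair changes only when an index favors the element that is behind, and this is an alternation.
\end{proof}

\section{Series-Parallel Graphs}\label{sec:graph}
We first define a sequence of sets of lines and bound its alternations. Then we build a read-once formula that is true on each set, but false on the intersection of consecutive sets.

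\subsection{Windows, Probes and Lines}
Fix an odd integer $q\ge3$ and an integer $k\ge1$. Put
\[
B=3q,\qquad M=9q,\qquad H_j=M^{-j},\qquad \sigma_j=3^{1-j}.
\]
An \emph{address} is a string $\omega=(u_1,v_1,\dots,u_k,v_k)$ of integers in $[-q,q]$. We order the $T=(2q+1)^{2k}$ addresses lexicographically. The \emph{$j$-prefix} of $\omega$ is $(u_1,v_1,\dots,u_j,v_j)$.

For $0\le j\le k$, an address determines the point
\[
c_j=\sum_{i=1}^j\,(u_iB^{-i},\;v_iH_i).
\]
Its \emph{window} of depth $j$, denoted by $W_j$, is the open axis-parallel rectangle with center $c_j$, width $B^{-j}$ and height $H_j$. Since $2q+1\le B$, we have $W_j\subset W_{j-1}$. Windows of depth $j$ are cells of a common grid, and different $j$-prefixes give different cells.

For points $z,z'$, write $z\le z'$ if the inequality holds in both coordinates.

\begin{observation}\label{obs:dom}
If $z\in W_j(\omega)$, $z'\in W_j(\omega')$ and $z\le z'$, then the $j$-prefix of $\omega$ equals or precedes that of $\omega'$.
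\end{observation}
Indeed, if $i\le j$ is the first index with $(u_i,v_i)\ne(u_i',v_i')$, then $z\le z'$ forces $u_i\le u_i'$ and $v_i\le v_i'$.

An address also determines $k+1$ \emph{probes}:
\[
z_j=c_{j-1}+\bigl(u_jB^{-j},\;(3u_j-v_j+\tfrac12)H_j\bigr)\quad(1\le j\le k),
\qquad z_{k+1}=c_k+(0,H_k/4).
\]
As $v_j$ increases, the window $W_j$ moves up and the probe $z_j$ moves down. Since $4q+\frac12<M/2$, we have
\begin{equation}\label{eq:inside}
z_j\in W_{j-1}\qquad(1\le j\le k+1).
\end{equation}

Define sets of slopes by
\[
A_k=\{0\},\qquad A_{j-1}=A_j\cup(\sigma_j-A_j).
\]
By downward induction, $A_j\subset[0,3^{-j}]$. Hence $\sigma_j-A_j\subset[2\cdot3^{-j},3\cdot3^{-j}]$.

Let $R=\mathbb Z[1/M]$. This ring contains all the slopes and the coordinates of all centers $c_j$. Since $M$ is odd, $R$ is disjoint from $\frac12+\mathbb Z$.

In this section a \emph{line} $\ell=(a,b)$ is the graph of $y=ax+b$, with $a\in A_0$ and $b\in R$. For a point $z=(x,y)$ we write $\ell(z)=ax+b-y$. A line has \emph{class} $j\le k$ if its slope is in $\sigma_j-A_j$, and class $k+1$ if its slope is $0$. Thus $A_j$ consists of the slopes of the classes greater than $j$.

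A line $\ell$ of class $j$ is \emph{on} at an address if $\ell(z_j)<0$, that is, if it passes strictly below its probe. Otherwise it is \emph{off}.

Let $1\le j\le k$ and $a\in A_j$, and put $\Delta=au_jB^{-j}-v_jH_j$. Then $|\Delta|\le2qH_j$. If $g$ has slope $a$ and $g'$ has slope $\sigma_j-a$, then, using $\sigma_jB^{-j}=3H_j$,
\begin{equation}\label{eq:step}
g(c_j)-g(c_{j-1})=\Delta,\qquad g'(z_j)-g'(c_{j-1})=-\Delta-H_j/2 .
\end{equation}

\begin{lemma}\label{lem:probe}
If $g$ has class $i$ and $0\le j<i$, then $|g(z_i)-g(c_j)|<H_j/2$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=i-1$, the left side equals $H_k/4$ if $i=k+1$. Otherwise it is at most $(2q+\frac12)H_i<H_{i-1}/2$, by the second identity in~\eqref{eq:step}. Passing from $j$ to $j-1$ adds at most $2qH_j$, by the first identity, and $H_j/2+2qH_j<H_{j-1}/2$.
\end{proof}

\subsection{Counting Alternations}
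Consider the sets of lines that are on, taken in the order of the addresses.

\begin{lemma}\label{lem:alt}
Every pair of lines has at most $s_0=80q+61$ alternations.
\end{lemma}
\begin{proof}
Parallel lines use the same probe, so only the lower one can be favored. Now let $\ell$ have larger slope than $\ell'$, and let $o$ be their intersection point. Both slopes are nonnegative. Therefore, for every point $z$:
\begin{itemize}
\item[(L)] if $\ell(z)<0\le\ell'(z)$, then $z\le o$ and $z$ is strictly to the left of $o$;
\item[(R)] if $\ell'(z)<0\le\ell(z)$, then $o\le z$ and $z$ is strictly to the right of $o$.
\end{itemize}

\emph{Case (I): both lines have class $i$.} Then $i\le k$. Let $\omega$ favor $\ell$ and let $\omega'$ favor $\ell'$. By (L) and (R), $z_i(\omega)\le z_i(\omega')$, with strict inequality in the first coordinate. By~\eqref{eq:inside} and Observation~\ref{obs:dom}, the $(i-1)$-prefix of $\omega$ equals or precedes that of $\omega'$. If the prefixes are equal, then $u_i<u_i'$. In both cases $\omega$ precedes $\omega'$, so there is at most one alternation.

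\emph{Case (II): $\ell$ has class $i$ and $\ell'$ has a larger class.} Group the addresses into consecutive \emph{blocks} according to their $(i-1)$-prefix. Within a block, the probes of both lines lie in the same window $W_{i-1}$. Call the block \emph{exceptional} if this window meets both lines.

In any other block the window lies strictly on one side of one of the lines. That line has the same sign at both probes. So the states of both lines are given by their signs at a single point of the window, namely the probe of the other line.

Suppose $\omega$ favors $\ell$ and $\omega'$ favors $\ell'$, and neither is in an exceptional block. By (L) and (R), their windows contain points $z$ and $z'$ with $z\le o\le z'$. The two windows differ, because an axis-parallel rectangle containing $z$ and $z'$ contains $o$. By Observation~\ref{obs:dom}, $\omega$ precedes $\omega'$. Thus at most one alternation remains when the exceptional blocks are deleted.

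Next we count the exceptional blocks. Scale the axes by $B^{i-1}$ and $M^{i-1}$. The windows of depth $i-1$ become unit squares centered at integer points. The slope of $\ell$ is now in $[\frac23,1]$, and that of $\ell'$ is in $[0,\frac13]$. If a square meets both lines, their vertical distances from its center are less than $1$ and $\frac23$, respectively. The slopes differ by at least $\frac13$, so the center is at horizontal distance less than $5$ from $o$. This leaves at most $10$ columns, and $\ell'$ meets at most two squares in each. Hence there are at most $20$ exceptional blocks.

Within a block, the state of $\ell$ depends only on $(u_i,v_i)$, and for fixed $u_i$ it changes at most once. The block therefore splits into at most $4q+2$ intervals on which the state of $\ell$ is constant. On each interval only one of the two lines can be favored. Restoring an exceptional block thus adds at most $4q+3$ alternations, and the total is at most $1+20(4q+3)=s_0$.
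\end{proof}

\subsection{The Read-Once Formula}
Fix an address and a line $\ell$ with slope in $A_j$. Let $\ell^{(j)}$ be the vertical translate of $\ell$ by an integer multiple of $H_j$ that satisfies
\[
|\ell^{(j)}(c_j)|<H_j/2 .
\]
It exists and is unique, because $\ell(c_j)/H_j\in R$. The line $\ell^{(0)}$ does not depend on the address.

For each line $\ell=(a,b)$ with $a\in A_j$ we define a formula $F_j[\ell]$, which does not depend on the address. The formula $F_0[\ell]$ is a single variable, \emph{labeled} $\ell^{(0)}$. For $j\ge1$,
\begin{equation}\label{eq:formula}
F_j[a,b]=\bigvee_{\mu=0}^{M-1}\Bigl(F_{j-1}[a,\;b+\mu H_j]\ \wedge\ F_{j-1}[\sigma_j-a,\;-b-\mu H_j]\Bigr).
\end{equation}
Every leaf is a new variable, even if its label occurs elsewhere. So $F_j[\ell]$ is read-once and has $(2M)^j$ variables. At a given address, a variable is true when its label is on.

The next lemma shows that this fixed formula follows the translate of $\ell$ that passes through the current window.

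\begin{lemma}\label{lem:select}
At every address, $F_j[\ell]$ is true if and only if $\ell^{(j)}$ is on. For $j\ge1$, the only term of~\eqref{eq:formula} that can be true is the one for which $b+\mu H_j$ is congruent to the intercept of $\ell^{(j)}$ modulo $H_{j-1}$.
\end{lemma}
\begin{proof}
The case $j=0$ is the definition. Let $j\ge1$, fix $\mu$, and put
\[
g=(a,\;b+\mu H_j)^{(j-1)},\qquad g'=(\sigma_j-a,\;-b-\mu H_j)^{(j-1)} .
\]
By induction, term $\mu$ is true if and only if both $g$ and $g'$ are on.

Write $c_{j-1}=(x,y)$. Modulo $H_{j-1}$, the sum $g(c_{j-1})+g'(c_{j-1})$ equals $\sigma_jx-2y$. This is a multiple of $H_{j-1}$, since $x\in B^{1-j}\mathbb Z$, $y\in H_{j-1}\mathbb Z$ and $\sigma_jB^{1-j}=H_{j-1}$. The sum has absolute value less than $H_{j-1}$, so it is zero. Now~\eqref{eq:step} gives
\[
g'(z_j)=-g(c_j)-H_j/2 .
\]
The line $g'$ has class $j$, so it is on if and only if $g(c_j)>-H_j/2$. The line $g$ has class greater than $j$, so by Lemma~\ref{lem:probe} it is off if $g(c_j)\ge H_j/2$. Hence the term is true if and only if $|g(c_j)|<H_j/2$ and $g$ is on.

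Since $g$ is a translate of $\ell$ by a multiple of $H_j$, the first of these conditions says that $g=\ell^{(j)}$. This requires the congruence in the statement, which holds for exactly one $\mu$. For that $\mu$ we do have $g=\ell^{(j)}$, because~\eqref{eq:step} gives $|\ell^{(j)}(c_{j-1})|<(2q+\frac12)H_j<H_{j-1}/2$.
\end{proof}

From now on let $F=F_k[0,0]$ and $G=G(F)$. Let $S_h$ be the set of variables that are true at the $h$th address. The number of variables is $m=(18q)^k$, and
\begin{equation}\label{eq:count}
T=(2q+1)^{2k}=m^{2-\varepsilon_q}\Bigl(1+\frac1{2q}\Bigr)^{2k}.
\end{equation}

\begin{corollary}\label{cor:sets}
We have $F(S_h)=1$ for all $h$, and $F(S_h\cap S_{h+1})=0$ for all $h<T$. Every pair of variables has at most $s_0$ alternations.
\end{corollary}
\begin{proof}
For $\ell=(0,0)$, the line $\ell^{(k)}$ is the horizontal line through $c_k$. It passes below $z_{k+1}$, so it is on. By Lemma~\ref{lem:select}, exactly one term of $F$ is true, namely the one with $\mu\equiv v_k\pmod M$.

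At consecutive addresses the values of $v_k$ differ by $1$ or $2q$, so the true terms differ. Each term is therefore false on $S_h$ or on $S_{h+1}$, and by monotonicity it is false on their intersection. The last claim follows from Lemma~\ref{lem:alt}; variables with the same label have no alternations.
\end{proof}

\subsection{Kinetic MST and Bottleneck Edge}
Let $\pi_1,\dots,\pi_T$ be the orders that Lemma~\ref{lem:orders} gives for $S_1,\dots,S_T$. Let $\rho_h(e)\in\{1,\dots,m\}$ be the position of $e$ in $\pi_h$. The \emph{bottleneck edge} is the heaviest edge on the MST path from the source to the sink.

\begin{theorem}\label{thm:graph}
For every odd $q\ge3$ and every $k\ge1$, there is a series-parallel graph with $m=(18q)^k$ edges and continuous edge weights, any two of which are equal at most $80q+61$ times, whose MST and bottleneck edge each change at least $m^{2-\varepsilon_q}$ times.
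\end{theorem}
\begin{proof}
Give edge $e$ of $G$ the weight $\rho_h(e)$ at time $h$, and interpolate linearly. Two weights meet once for each change of their relative order, hence at most $s_0$ times.

At time $h$, the set $S_h$ consists of the lightest edges and connects the source to the sink. By Observation~\ref{obs:minimax}, the MST path between them lies in $S_h$. It therefore lies in the subgraph of the unique true term of $F$. This term changes at every step, so the paths at times $h$ and $h+1$ have no common edge. This gives at least $T-1\ge(2q)^{2k}=m^{2-\varepsilon_q}$ changes.
\end{proof}

\section{Euclidean Minimum Spanning Tree}\label{sec:emst}
We first draw $G$ with stationary points. Then we add moving points that play the sequence $\pi_1,\dots,\pi_T$ a total of $m$ times. Finally we bound the order of the motion.

\subsection{The Stationary Points}
Number the variables of $F$ from left to right by $1,\dots,m$, and put
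\[
a_e=(20e-10,\,0),\qquad b_e=(20e,\,0).
\]
A \emph{wire} is a connected subgraph of the square grid with vertex set $(10\mathbb Z)^2$, viewed as a subset of the plane.

\begin{lemma}\label{lem:draw}
The vertices of $G$ can be represented by pairwise disjoint wires in $[10,20m]\times[-10k,10k]$, so that each edge $e$ joins the vertices whose wires contain $a_e$ and $b_e$. The wire of the source contains $a_1$, and the wire of the sink contains $b_m$.
\end{lemma}
\begin{proof}
We draw a subformula $F_j[\ell]$ with variables $e,\dots,f$ in the box $[20e-10,20f]\times[-10j,10j]$. We maintain that the source wire contains $a_e$ and is the only wire meeting the left side of the box. Likewise, the sink wire contains $b_f$ and is the only wire meeting the right side. For $j=0$ the wires are the points $a_e$ and $b_e$.

Let $j\ge1$. For each term of~\eqref{eq:formula}, join the sink of its first factor to the source of its second factor by the grid edge between them on the $x$-axis. The terms now occupy disjoint boxes within $|y|\le10(j-1)$, and they satisfy the same condition on their sides.

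Along the left side of each term's box, draw a segment from the $x$-axis up to height $10j$, and join the upper ends horizontally. Along each right side, draw a segment from the $x$-axis down to height $-10j$, and join the lower ends horizontally. This merges all the sources and merges all the sinks. It creates no other contact and preserves the condition on the sides.
\end{proof}

Let $K\ge16$ be a large number, fixed in Lemma~\ref{lem:order} below, and put
\[
\eta_g=\exp(-K^g),\qquad \alpha_e=\eta_{e+m}\quad(2-m\le e\le2m-1).
\]
Place a stationary point at every integer point of every wire. For each $e\in\{1,\dots,m\}$, add a stationary \emph{contact point} at $(20e-1-\alpha_e,\,0)$.

\subsection{The Moving Points}
There are $2m-1$ moving points $p_i$, for $1-m\le i\le m-1$, which we call \emph{shuttles}. Their positions are
\begin{equation}\label{eq:shuttle}
p_i=\bigl(20(i+\theta)-7-w_i,\ \tfrac12\bigr),
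\end{equation}
where $\theta\in[1,m]$ and the small displacements $w_i>0$ are functions of time. For $1\le h\le T$, put
\[
\delta(e,h)=\begin{cases}\eta_{(h+4)m-\rho_h(e)}&\text{if }1\le e\le m,\\ 0&\text{otherwise.}\end{cases}
\]
Note that $\delta(e,h)\le\eta_{4m}\le\alpha_e$. For $1\le\tau\le m$ and $1\le h\le T$, the \emph{configuration} $C(\tau,h)$ is given by
\[
\theta=\tau,\qquad w_i=\alpha_{i+\tau}+\delta(i+\tau,h).
\]
If $e=i+\tau$ lies in $\{1,\dots,m\}$, we say that $p_i$ is \emph{docked} at edge $e$.

The motion consists of \emph{rounds} $\tau=1,\dots,m$, and every move in it is linear. Round $\tau$ starts at $C(\tau,1)$ and has two parts.
\begin{itemize}
\item \emph{Play.} For $h=1,\dots,T-1$, \emph{step} $h$ goes from $C(\tau,h)$ to $C(\tau,h+1)$. The docked shuttles move one at a time, in the order $\pi_{h+1}$ of their edges.
\item \emph{Transit} (omitted for $\tau=m$). First $\theta$ increases to $\tau+1$, with all $w_i$ fixed. Then the $w_i$ change to their values in $C(\tau+1,1)$, one at a time, in decreasing order of $i$.
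\end{itemize}
At all times $0<w_i\le2\eta_2<\frac12$. The $w_i$ never increase, so the shuttles move only to the right. No two points collide.

\begin{lemma}\label{lem:changes}
No tree is an EMST in both $C(\tau,h)$ and $C(\tau,h+1)$.
\end{lemma}
\begin{proof}
Form a \emph{cluster} for each vertex of $G$. It contains the points on the wire of that vertex. In addition, the shuttle docked at $e$ belongs to the cluster of $a_e$, and the contact point of $e$ belongs to the cluster of $b_e$. Each cluster is connected by segments of length at most $4$.

Consider the pairs at distance less than $7$ in $C(\tau,h)$. Different wires are at least $10$ apart. A wire point at distance less than $7$ from the shuttle docked at $e$ lies in $(20e-15,20e)\times(-8,8)$. Every grid edge meeting this rectangle is incident to $a_e$, so the point is on the wire of $a_e$. In the same way, a wire point at distance less than $7$ from the contact point of $e$ is on the wire of $b_e$. Shuttles and contact points of different edges are more than $7$ apart, and undocked shuttles are more than $7$ from all other points.

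So the only such pairs that are not inside a cluster consist of the shuttle and the contact point of one edge $e$. Their difference vector is
\[
\bigl(6+\delta(e,h),\ -\tfrac12\bigr).
\]
Its length lies between $6$ and $7$ and increases strictly with $\rho_h(e)$. Since $S_h$ is an initial segment of $\pi_h$, there is a threshold $d_h\in(6,7)$ such that this length is below $d_h$ exactly when $e\in S_h$. We choose $d_h$ different from all distances in the configuration.

As $F(S_h)=1$, the points $a_1$ and $b_m$ are connected by segments shorter than $d_h$. By Observation~\ref{obs:minimax}, their path in any EMST passes between clusters only through edges of $S_h$. If one tree were an EMST in both configurations, its path would pass between clusters only through edges of $S_h\cap S_{h+1}$. This contradicts Corollary~\ref{cor:sets}.
\end{proof}

\subsection{The Motion Is Pseudo-Algebraic}
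The next lemma says that a polynomial in rapidly shrinking variables rarely vanishes, whatever the sizes of its coefficients. We use it twice: for the rounds, and for the steps within a round.

\begin{lemma}\label{lem:descent}
Let $N=(D+1)^r$, $\Lambda\ge0$ and $K>16(D+\Lambda+\ln N)$. Divide a time interval into consecutive closed intervals, called \emph{epochs}. Let $y_1,\dots,y_r$ be positive functions of time, and suppose that $\xi_i=-\ln y_i$ satisfy:
\begin{itemize}
\item[(i)] $\xi_1\ge1$ and $\xi_{i+1}\ge\frac K2\xi_i$ at all times;
\item[(ii)] $\xi_i(t')\ge\frac K2\xi_i(t)$ whenever $t$ is in epoch $h$ and $t'$ is in epoch $h+2$ or later.
\end{itemize}
Let $\Psi=\sum_\mu \gamma_\mu(t)\,y^\mu$ be a nonempty sum over distinct monomials $y^\mu$ of degree at most $D$. Let $U$ be a set of epochs on whose union each $\gamma_\mu$ is nonzero and $\ln|\gamma_\mu|$ varies by at most $\Lambda$. Then $\Psi$ has a zero in at most $N^2$ epochs of $U$.
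\end{lemma}
\begin{proof}
There are at most $N$ terms. At a zero of $\Psi$ in an epoch of $U$, the largest term in absolute value is at most $N$ times the second largest. So some pair $\mu\ne\mu'$ satisfies
\[
\bigl|\,\langle\mu-\mu',\xi\rangle-\ln|\gamma_\mu/\gamma_{\mu'}|\,\bigr|\le\ln N .
\]
Charge the epoch to this pair, and put $\nu=\mu-\mu'$. At two zeros charged to the same pair, the values of $\langle\nu,\xi\rangle$ differ by at most $2\Lambda+2\ln N<K/8$.

Let $i$ be the last index with $\nu_i\ne0$. Since $\nu$ is an integer vector with $\sum_j|\nu_j|\le2D$, condition (i) gives
\[
\xi_i/2\le|\langle\nu,\xi\rangle|\le2D\xi_i .
\]
If $t$ and $t'$ are as in (ii), it follows that
\[
|\langle\nu,\xi(t')\rangle|-|\langle\nu,\xi(t)\rangle|\ge(K/4-2D)\,\xi_i(t)\ge K/8 .
\]
Hence each pair is charged for at most two epochs, and the total is at most $2\binom N2\le N^2$.
\end{proof}

\begin{lemma}\label{lem:order}
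If $K$ is sufficiently large, the motion has order $O(q(D+1)^{6r})$ for every type $(r,D)$. The implied constant is absolute.
\end{lemma}
\begin{proof}
Let $\Phi$ be a test of type $(r,D)$, let $Z$ be the set of times at which it vanishes, and put $N=(D+1)^r$. The coordinates of stationary points can be absorbed into the coefficients. So we may assume that $\Phi$ involves only shuttles, and that $r<2m$.

During one linear move, $\Phi$ is a polynomial of degree at most $D$ in time. Thus a move meets at most $D$ components of $Z$. The total number $L$ of moves does not depend on $K$. If $D\ge L$, then $Z$ has at most $D^2$ components and we are done. Only finitely many types remain. We fix $K$ so that Lemma~\ref{lem:descent} applies to all of them, with $\Lambda=D\ln m$.

\emph{Few rounds meet $Z$.} Substituting~\eqref{eq:shuttle} gives $\Phi=\sum_\mu \gamma_\mu(\theta)w^\mu$, where the $\gamma_\mu$ are polynomials of degree at most $D$. Discard those that are identically zero. If none remain, $Z$ is connected.

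Let $U$ be the set of rounds $\tau$ for which $[\tau,\tau+1]$ is at distance at least $1$ from every complex root of every $\gamma_\mu$. At most $3DN$ rounds are outside $U$. If $\zeta$ is such a root, and $\theta,\theta'$ are values taken in rounds of $U$, then
\[
|\theta-\zeta|/|\theta'-\zeta|\le1+|\theta-\theta'|\le m .
\]
So $\ln|\gamma_\mu|$ varies by at most $D\ln m$ on these rounds.

We apply Lemma~\ref{lem:descent} with the rounds as epochs. The variables are the $w_i$ of the tested shuttles, in increasing order of $i$. Throughout round $\tau$ we have $w_i\le2\alpha_{i+\tau}$ and, if $\tau<m$, also $w_i\ge\alpha_{i+\tau+1}$. Since $K^{g+1}-\ln2\ge\frac K2K^g$, condition (ii) follows.

For condition (i), let $i<i'$. In the transit, $w_{i'}$ changes before $w_i$. So at every time in round $\tau$ one of the following holds:
\begin{itemize}
\item $w_i$ has not begun its transit change, and then $w_i\ge\alpha_{i+\tau}$ and $w_{i'}\le2\alpha_{i+\tau+1}$;
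\item $w_{i'}$ has finished its transit change, and then $w_i\ge\alpha_{i+\tau+1}$ and $w_{i'}\le2\alpha_{i+\tau+2}$.
\end{itemize}
In both cases $-\ln w_{i'}\ge\frac K2(-\ln w_i)$. Also $w_i\le2\eta_2$ gives $-\ln w_i\ge1$. Therefore at most $3DN+N^2\le4N^2$ rounds meet $Z$.

\emph{Each round meets few components of $Z$.} Fix a round $\tau$. In its transit the tested shuttles make at most $r+1$ linear moves and otherwise rest. So the transit meets at most $(r+1)D$ components.

During the play, put $y_e=w_{e-\tau}-\alpha_e$ for each edge $e$ at which a tested shuttle is docked. All other tested coordinates are constant, so $\Phi$ is a polynomial in the $y_e$ with constant coefficients. If this polynomial is constant, the play meets at most one component. Assume that it is not.

Call step $h$ \emph{turning} if $\pi_h$ and $\pi_{h+1}$ order the tested edges differently. By Corollary~\ref{cor:sets} and Lemma~\ref{lem:orders}, there are at most $\binom r2s_0$ turning steps. They divide the other steps into at most $\binom r2s_0+1\le r^2s_0$ runs.

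We apply Lemma~\ref{lem:descent} to each run, with the steps as epochs and all of them in $U$. The variables are the $y_e$, listed in the reverse of the common order of their edges. During step $h$,
\[
K^{(h+3)m}\le-\ln y_e\le K^{(h+5)m-1},
\]
which gives (ii). For (i), let $e$ precede $f$ in both $\pi_h$ and $\pi_{h+1}$. The shuttle at $e$ moves before the shuttle at $f$. So at every time in the step, either $y_e\le\delta(e,h)$ and $y_f=\delta(f,h)$, or $y_e=\delta(e,h+1)$ and $y_f\ge\delta(f,h+1)$. In both cases $-\ln y_e\ge K(-\ln y_f)$.

Thus at most $N^2$ steps of each run meet $Z$. Including the turning steps, at most $r^2s_0(N^2+1)$ steps of the round meet $Z$. In a step the tested shuttles make at most $r$ linear moves, so the step meets at most $rD$ components.

Multiplying by the number of rounds that meet $Z$, we find that $Z$ has $O(s_0r^3DN^4)$ components. Since $r^3\le4\cdot2^r\le4N$ and $D\le N$, this is $O(qN^6)$.
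\end{proof}

\subsection{Kinetic EMST}
We can now prove the main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every odd $q\ge3$ and every sufficiently large $n$, there is a continuous motion of $n$ points in the plane, in general position, such that
\begin{itemize}
\item[(a)] the motion has order $Cq(D+1)^{6r}$ for every type $(r,D)$, and
\item[(b)] the EMST changes $\Omega(n^{3-\varepsilon_q})$ times, where $\varepsilon_q=\log81/\log(18q)$.
\end{itemize}
\end{theorem}
\begin{proof}
The construction has at most $20m(20k+1)+3m\le500mk$ points. Choose the largest $k$ with $500k(18q)^k\le n$. Then $m=\Omega(n/k)$. Bring the number of points to $n$ by adding stationary points far from the construction and from one another. This affects neither Lemma~\ref{lem:changes} nor Lemma~\ref{lem:order}.

Now translate each trajectory by its own small constant vector. The set of tests of each type is invariant under such translations, so Lemma~\ref{lem:order} gives (a). If the vectors are small enough, there are no collisions, and in each configuration the same pairs lie below the threshold $d_h$. So the proof of Lemma~\ref{lem:changes} still applies.

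At the endpoints of each move, the difference between the squared distances of two different pairs is a nonzero polynomial in the translation vectors. Choose the vectors so that none of these finitely many polynomials vanishes. Then no tie persists throughout a move, so the motion is in general position. Moreover, the EMST is unique in each $C(\tau,h)$.

By Lemma~\ref{lem:changes} and~\eqref{eq:count}, the number of changes is at least
\[
m(T-1)=\Omega\Bigl((n/k)^{3-\varepsilon_q}\bigl(1+\tfrac1{2q}\bigr)^{2k}\Bigr)=\Omega(n^{3-\varepsilon_q}).
\]
\end{proof}

For comparison we include the known upper-bound argument~\cite{KTI,RZ,RAKWZ}, in the present model.

\begin{corollary}\label{cor:tight}
Let $f_s(n)$ be the maximum number of changes of the EMST over planar motions of $n$ points that are in general position and have order $s$ for type $(4,2)$. For every sufficiently large constant $s$,
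\[
f_s(n)=\Omega\bigl(n^{3-O(1/\log s)}\bigr)\qquad\text{and}\qquad f_s(n)=O\bigl(n^3\beta_{s+2}(n)\bigr).
\]
\end{corollary}
\begin{proof}
For the lower bound, take $q=\Theta(s)$ in Theorem~\ref{thm:main}.

For the upper bound, fix a point $p$ and one of its six wedges. Membership in the wedge is decided by two linear tests, so each other point lies in it during $O(s)$ time intervals. By Theorem~\ref{thm:ds}, the nearest point to $p$ in the wedge changes $O(n\beta_{s+2}(n))$ times. Hence the edges of the Yao graph have $O(n^2\beta_{s+2}(n))$ lifetimes in total.

At most $6n$ edges are present at once, so $O(n^3\beta_{s+2}(n))$ pairs of lifetimes overlap. The EMST is the MST of the Yao graph~\cite{Yao}. It can change only when that graph changes or when two of its edges have equal length. The latter happens at most $s$ times for each overlapping pair of different edges.
\end{proof}

Every change of the EMST forces an event, so Theorem~\ref{thm:main} also gives the following.

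\begin{corollary}
Fix $c>0$ and a type $(r,D)$. There is a constant $s$ such that no KDS maintains the planar EMST with $O(n^{3-c})$ events on all motions of order $s$ for type $(r,D)$. This holds regardless of its space, locality and processing time.
\end{corollary}

\begin{remark}
The proof of Lemma~\ref{lem:changes} is valid in every $L_p$ metric, $1\le p\le\infty$. Its lower bounds on distances hold in $L_\infty$, its upper bounds hold in $L_1$, and the $L_p$-length of $(6+\delta,-\frac12)$ increases strictly with $\delta\geq 0$. So on the same motion any $L_p$-MST changes $\Omega(n^{3-\varepsilon_q})$ times. By placing the construction in a coordinate plane, the lower bounds extend to $\mathbb R^d$ for every $d\ge2$.
\end{remark}

\section{Discussion and Open Problems}\label{sec:disc}
We have shown that $3$ is the best exponent for the number of EMST changes that is valid for all pseudo-algebraic motions. For graphs with $m$ edges the corresponding exponent is $2$. The smaller exponents known for polynomial trajectories therefore depend on more than a constant bound on the number of roots of each test. Any KDS that attains such an exponent for all degrees must use more as well.

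Two questions remain in the pseudo-algebraic model. First, we have no upper bound of the form $f_s(n)=O(n^{3-c_s})$, with $c_s>0$, for each fixed $s$. Chan's bound for levels~\cite{Chan05} suggests that one may exist. Second, our construction needs order $2^{O(1/\varepsilon)}$ to reach the exponent $3-\varepsilon$. We do not know whether order polynomial in $1/\varepsilon$ is enough.

For polynomial trajectories of bounded degree, and even for linear motion, finding the tight bound asked for in~\cite{RAKWZ} remains open.

\end{document}
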